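\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ab}[1]{\mathbf{#1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pol}{\mathrm{Pol}\,}
\newcommand{\Sym}{\mathrm{Sym}}

\title[Short relational descriptions of finite algebras]{Short and computable relational descriptions of finite algebras with few subpowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aichinger, Mayr, and McKenzie showed that the clone of a finite algebra $\ab{A}$ with few subpowers is determined by a single relation $R$. We prove that every subalgebra of $\ab{A}^n$ has a primitive-positive definition over $R$ of length polynomial in $n$, and that such a definition can be found from generators in polynomial time. This confirms a conjecture of Bul\'{\i}n and Kompatscher. We also show that $R$ can be computed from the operation tables if $\ab{A}$ has finite type, which answers a question of Aichinger, Mayr, and McKenzie. Finally, the subpower membership problem is solvable in polynomial time for every finite algebra with few subpowers, and thus for every finite algebra with a Malcev term.
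\end{abstract}

\maketitle

\section{Introduction}

A finite algebra $\ab{A}$ can be described up to term equivalence in two ways. One may list operations that generate its clone, or one may list relations from which all subalgebras of its finite powers, its \emph{subpowers}, are definable by primitive-positive formulas. This paper is concerned with the cost of passing from the first description to the second: can the relations be found, and how long do the formulas have to be? In general no finite list of relations will do, and it is undecidable whether one exists \cite{Mo}.

The situation is better if $\ab{A}$ has \emph{few subpowers}, that is, if $\ab{A}^n$ has at most $2^{q(n)}$ subalgebras for some polynomial $q$. Finite groups, rings, loops, and lattices have this property, as do all finite algebras with a Malcev or a near-unanimity term \cite{BIM}. E.~Aichinger, P.~Mayr, and R.~McKenzie \cite[Theorem~6.2, Corollary~6.4]{AMM} proved that for such an algebra a single relation $R$ suffices to define all subpowers. L.~Barto \cite{Ba} proved the converse for algebras in congruence modular varieties. The proof in \cite{AMM} obtains $R$ from a well partial order, and its authors ask how to find $R$ algorithmically \cite[Section~7]{AMM}. Their bound on the length of the defining formulas is exponential in $n$, even for groups \cite[Corollary~6.5]{AMM}.

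Counting formulas shows that definitions of polynomial length can exist only for algebras with few subpowers. J.~Bul\'{\i}n and M.~Kompatscher \cite[Conjecture~1.1]{BK} conjectured that they exist for all of these, and asked whether they can be computed efficiently. The conjecture was known for two-element algebras \cite{LW} and, more generally, for algebras that generate residually finite varieties \cite{BK}. It was open for Malcev algebras. Theorem~\ref{thm:main} settles all three questions: short definitions exist for every finite algebra with few subpowers, they can be computed in polynomial time, and for algebras of finite type $R$ is computable.

These questions are tied to the \emph{subpower membership problem} $\mathrm{SMP}(\ab{A})$, which asks whether given tuples $s_1,\dots,s_m\in A^n$ generate a given tuple $b$. This problem can be EXPTIME-complete \cite{Koz}. R.~Willard asked whether it is in P for every finite Malcev algebra, and the same question for algebras with few subpowers is raised in \cite{IMM}. For algebras of finite type with few subpowers it was known to be in NP \cite{BMS}. Polynomial-time algorithms were known for groups expanded by multilinear operations (Willard), for supernilpotent Malcev algebras \cite{Ma}, for algebras with few subpowers in residually finite varieties \cite{BMS}, and for certain $2$-nilpotent algebras \cite{Kom,Wy}. Corollary~\ref{cor:smp} gives a positive answer in general, with no restriction on the type.

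\section{Algebras and clones}\label{sec:ac}

We use the terminology of \cite{AMM,HM} and write $[n]:=\{1,\dots,n\}$. Throughout, $\ab{A}$ is a finite algebra with $a\ge2$ elements whose operations have positive arity, and $C$ is its clone of term operations. The set $C^{[n]}$ of $n$-ary members of $C$ is a subuniverse of $\ab{A}^{A^n}$, and hence a relation of arity $a^n$. Subpowers are nonempty. A \emph{primitive-positive formula over $R$} is an existentially quantified conjunction of equalities and atomic formulas $R(v_1,\dots,v_r)$.

By \cite{BIM}, $\ab{A}$ has few subpowers if and only if it has a $k$-edge term for some $k\ge2$, and in that case it generates a congruence modular variety. By \cite[Theorem~3.5]{KS}, having a $k$-edge term is equivalent to having a $(k+3)$-ary \emph{parallelogram term} $t$ that satisfies
\begin{equation}\label{eq:par}
\begin{aligned}
t(x,x,y,\;z,y,\dots,y)&=y,\\
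t(y,x,x,\;y,\dots,y,z,y,\dots,y)&=y,
\end{aligned}
\end{equation}
where in the second line $z$ is in any one of the positions $5,\dots,k+3$. We also need the following facts from tame congruence theory.

\begin{lem}[Hobby and McKenzie]\label{lem:tct}
Let $\ab{S}$ be a finite algebra in a congruence modular variety, let $\alpha\prec\beta$ be congruences of $\ab{S}$, and let $(u,v)\in\beta\setminus\alpha$. Then $\ab{S}$ has a unary polynomial $f$ with $(f(u),f(v))\notin\alpha$ whose image $U:=f(S)$ satisfies one of the following.
\begin{enumerate}
\item $|U|=2$.
\item $|U|$ is a prime power, and $\ab{S}$ has a ternary polynomial $m$ such that for all $x,y\in U$ we have $m(x,x,y)=y$ and $z\mapsto m(z,x,y)$ permutes $U$.
\end{enumerate}
\end{lem}
\emph{Proof:}
All references are to \cite{HM}. By Theorems 2.8 and 2.11 we can choose $f$ so that $U$ is an $(\alpha,\beta)$-minimal set. By Theorem~8.5, $U$ equals its body and has type $\mathbf2$, $\mathbf3$, or $\mathbf4$. Bodies of type $\mathbf3$ or $\mathbf4$ have two elements (Lemma~4.17). In type $\mathbf2$, Lemma~4.20 provides $m$. In this case the algebra induced on the body is E-minimal (Theorem~4.31), and so it has prime power order (Theorem~13.9).
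\qed

\medskip
Our proof combines two new results. The first is that the subpowers of $\ab{A}$ are solution sets of polynomial equations of bounded degree over prime fields (Theorem~\ref{thm:equations}). Its proof starts from the parallelogram property of critical relations due to K.~Kearnes and \'A.~Szendrei \cite{KS}. It then shrinks a relation by coordinatewise unary maps, as D.~Zhuk does in \cite{Zh}, and ends with a variant of Sims's sifting procedure for permutation groups.

The equations satisfied by the sets $C^{[n]}$ form a module over the category of finite sets. The second result (Theorem~\ref{thm:efficient}) implies that each short element of such a module follows from a fixed finite set of generators in polynomially many steps. We begin with this linear part.

\section{Preliminaries on modules}\label{sec:modules}

Let $\F$ be a finite field. A \emph{module} $M$ is a contravariant functor from nonempty finite sets to vector spaces over $\F$. Thus a map $\sigma\colon J\to I$ induces a linear map $\sigma^*\colon M(I)\to M(J)$. Morphisms are natural transformations. Kernels, quotients, sums, and tensor products are formed separately for each $I$. Elements of $M([n])$ are said to lie \emph{in arity $n$}.

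For a nonempty finite set $B$, let $P_B(I)$ be the vector space with basis $B^I$, and let $\sigma^*c:=c\circ\sigma$. Every $\xi\in M(B)$ determines a morphism $P_B\to M$, $c\mapsto c^*\xi$, and every morphism $P_B\to M$ has this form. Hence $P_B$ is projective. A \emph{free module} is a finite direct sum of modules $P_B$, and the \emph{finitely generated} modules are the quotients of free modules. A module generated in arities at most $K$ is generated in arity $K$, because $[m]$ is a retract of $[K]$ for $m\le K$.

Part (1) of the next lemma is due to S.~Sam and A.~Snowden \cite{SS}. Part (2) is Buchberger's algorithm in their setting.

\begin{lem}\label{lem:groebner}
\mbox{}
\begin{enumerate}
\item Submodules of finitely generated modules are finitely generated.
\item Given free modules $F,F'$, finite generating sets of submodules $N\le F$ and $N'\le F'$, and a morphism $\alpha\colon F\to F'$ with $\alpha(N)\le N'$, one can decide whether the induced morphism $F/N\to F'/N'$ is injective.
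\end{enumerate}
\end{lem}
\emph{Proof:}
Order the basis of a free module in arity $n$ first by the summand and then lexicographically. Call $\sigma\colon[n]\to[m]$ \emph{rigid} if it is onto and $\min\sigma^{-1}(1)<\dots<\min\sigma^{-1}(m)$. Then $\sigma^*$ strictly preserves the order of basis elements.

For a submodule $Q$ of a free module and $K\in\N$, let $G_K(n)$ be the set of all $\sigma^*g$ with $g\in Q([m])$, $m\le K$, and $\sigma\colon[n]\to[m]$ rigid. Call $K$ a \emph{bound} for $Q$ if the following holds for all $n$:
\begin{equation}\label{eq:lead}
\text{every leading term of $Q([n])$ is that of a member of $G_K(n)$.}
\end{equation}
Every infinite sequence of words over a finite alphabet contains a word $c$ and a later word $c\circ\sigma$ with $\sigma$ rigid; this follows from \cite[Lemma~3.2]{AMM}. Hence $Q$ has a bound $K$. Reducing leading terms shows that $Q$ is then generated in arities at most $K$. This proves (1).

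We claim that if $Q$ is generated in arities at most $K$ and \eqref{eq:lead} holds for $n\le K^2$, then $K$ is a bound. Every map is a rigid map followed by an injection, so $G_K(n)$ spans $Q([n])$. Suppose $\sigma_1^*g_1,\sigma_2^*g_2\in G_K(n)$ have the same leading term and leading coefficient. We can write $\sigma_i=\sigma_i'\tau$ with rigid maps $\sigma_i'$ and $\tau\colon[n]\to[m]$, where $m\le K^2$. By \eqref{eq:lead} for $m$, the difference $(\sigma_1')^*g_1-(\sigma_2')^*g_2$ is a combination of members of $G_K(m)$ whose leading terms are smaller than that of $(\sigma_1')^*g_1$. Applying $\tau^*$ gives the same for $\sigma_1^*g_1-\sigma_2^*g_2$. So every nonzero element of $Q([n])$ is a combination of members of $G_K(n)$ in which only one summand has the largest leading term. The claim follows. In particular a bound can be computed from generators of $Q$, by trying one $K$ after another.

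For (2) take $Q:=\{(x,\alpha x+y)\mid x\in F,\ y\in N'\}\le F\oplus F'$, and put the basis of $F$ below that of $F'$. A bound $K$ for $Q$ is also a bound for $Q\cap F=\alpha^{-1}(N')$. So it suffices to compare $\alpha^{-1}(N')$ with $N$ in arities at most $K$.
\qed

\medskip
Let $\F I$ be the vector space with basis $I$. We write tensor products by juxtaposition, and we call a tensor product of vectors simply a \emph{product}. For $\xi\in M(I)$ and $i_1,\dots,i_s\in I$, put
\[
(i_1\cdots i_s)\cdot\xi:=\sigma^*\xi\in M(I\sqcup[s]),
\]
where $\sigma$ fixes $I$ pointwise and sends $j\in[s]$ to $i_j$. Extend this linearly to $t\cdot\xi$ for $t\in(\F I)^{\otimes s}$. We say that $t$ \emph{kills} $\xi$ if $t\cdot\xi=0$. With the identification $P_I(J)=(\F I)^{\otimes J}$, the following rules are immediate.
\begin{itemize}
\item[(K1)] If $t$ kills $\xi$, then so does every $tt'$, with its tensor positions permuted in any way.
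\item[(K2)] If $\sigma\colon J\to I$ and $\sigma(t)$ kills $\xi$, then $t$ kills $\sigma^*\xi$.
\item[(K3)] If $t$ kills $\xi$, then the morphism $P_I\to M$ given by $\xi$ maps $t$ to $0$.
\item[(K4)] If $v_1^D,\dots,v_m^D$ kill $\xi$, then so does every product with at least $mD$ factors in the span of $v_1,\dots,v_m$.
\end{itemize}
For an equivalence relation $u$ on $I$, let $W_u\le\F I$ be the span of all $i-i'$ with $(i,i')\in u$. For $\rho\in I^r$ put
\[
\Delta_\rho:=\prod_{1\le\mu<\nu\le r}(\rho_\mu-\rho_\nu),
\]
with the factors in some fixed order.

\begin{de}
A module $M$ has \emph{rank $<r$} if for all $I$, all $\xi\in M(I)$, and all $\rho\in I^r$, some power of $\Delta_\rho$ kills $\xi$.
\end{de}

This property passes to submodules and quotients, and by (K2) it suffices to check it on generators. A module generated in arities less than $r$ therefore has rank $<r$. Only the zero module has rank $<1$.

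\begin{lem}\label{lem:fractions}
Let $\rho\in I^r$ and $D\in\N$. Then some power of $\Delta_\rho$ equals $\sum_{w\colon I\to[r]}q_w$, where $q_w$ is a linear combination of products that contain at least $D$ factors $i-\rho_\nu$ for every $i\in I$ and every $\nu\ne w(i)$.
\end{lem}
\emph{Proof:}
Take one copy of $\Delta_\rho^{2D}$ for each $i\in I$. In this copy, substitute $\rho_\mu-\rho_\nu=(i-\rho_\nu)-(i-\rho_\mu)$ and expand. In each resulting product and for all $\mu<\nu$, one of $i-\rho_\mu$ and $i-\rho_\nu$ occurs at least $D$ times. So for each $i$ there is at most one exceptional index $w(i)$.
\qed

\section{Efficient modules}\label{sec:efficient}

By Lemma~\ref{lem:groebner} every finitely generated module $M$ has a resolution
\[
\cdots\xrightarrow{\partial}F_1\xrightarrow{\partial}F_0\to M\to0
\]
by free modules. We call the elements of $\partial F_{j+1}$ \emph{boundaries}.

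\begin{de}
$M$ is \emph{efficient} if it has a free resolution with the following property. For each $j\ge0$ there are linear maps $h\colon F_j([n])\to F_{j+1}([n])$, $n\in\N$, such that $\partial hz=z$ for every boundary $z$, and the image under $h$ of a basis element can be computed, as a list of terms, in time polynomial in $n$.
\end{de}

The maps $h$ need not commute with the maps $\sigma^*$, and the polynomial may depend on $j$. Morphisms between free modules are given by finite data, so they are computable in the same sense. We will show that all finitely generated modules are efficient. The homological algebra that we use can be found in \cite[Section~2.2]{We}.

\begin{lem}\label{lem:exact}
If $M$ is efficient, then every free resolution of $M$ has the property in the definition. If $0\to M'\to M\to M''\to0$ is an exact sequence of finitely generated modules and $M''$ is efficient, then $M$ is efficient if and only if $M'$ is.
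\end{lem}
\emph{Proof:}
Given two resolutions $F,F'$ of $M$, there are chain maps $\alpha\colon F'\to F$ and $\beta\colon F\to F'$ and morphisms $s$ with $\beta\alpha-1=\partial s+s\partial$. If $h$ works for $F$, then $\beta h\alpha-s$ works for $F'$.

For the second statement, the horseshoe lemma gives an exact sequence of resolutions $0\to F'\to F\xrightarrow{\pi}F''\to0$ with $F_j=F_j'\oplus F_j''$. Let $\lambda\colon F_j''\to F_j$ and $\pi'\colon F_j\to F_j'$ be the splitting morphisms, let $h''$ work for $F''$, and put $\kappa:=\pi'(1-\partial\lambda h''\pi)$. If $\pi z$ is a boundary, then $\kappa z=z-\partial\lambda h''\pi z$, because the right side lies in $F'$.

Suppose $h'$ works for $F'$ and $z$ is a boundary of $F$. Then $\kappa z$ is a boundary of $F$ that lies in $F'$, and hence a boundary of $F'$. So $\lambda h''\pi+h'\kappa$ works for $F$. Conversely, suppose $h$ works for $F$ and $z$ is a boundary of $F'$. Then $\pi hz$ is a cycle in positive homological degree, and hence a boundary. So $\partial\kappa hz=\partial hz=z$, and $\kappa h$ works for $F'$.
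\qed

\begin{de}
A finitely generated module $E$ is \emph{$r$-split} if it has a grading $E(I)=\bigoplus_uE_u(I)$, indexed by the equivalence relations $u$ on $I$ with at most $r$ classes, such that
\begin{enumerate}
\item $\sigma^*E_u(I)\subseteq E_{\sigma^{-1}(u)}(J)$ for all $\sigma\colon J\to I$, and
\item if $(i,i')\in u$, then each element of $E_u(I)$ is killed by a power of $i-i'$.
\end{enumerate}
\end{de}

Graded submodules and graded quotients of $r$-split modules are $r$-split. An equivalence relation $v$ on $B$ gives $P_B$ a grading that satisfies (1), in which $c\in B^I$ has degree $c^{-1}(v)$.

\begin{lem}\label{lem:split}
Every $r$-split module $E$ is efficient.
\end{lem}
\emph{Proof:}
By choosing homogeneous generators at each step we obtain a free resolution $F$ of $E$ whose summands $P_B$ are graded as above and whose maps preserve degrees. By (K4) there is $D\in\N$ such that each of the chosen generators $\eta\in E_v(B)$ of $E$ is killed by all products with at least $D$ factors in $W_v$.

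Fix a nonempty set $Z$ with $|Z|\le r$, and consider the following category $\mathcal D$. An object is a finite set $I\supseteq Z$ in which each $i\in I\setminus Z$ carries a label $(\zeta(i),l(i))\in Z\times[D]$. A morphism is a map that fixes $Z$ pointwise and sends labelled elements to elements with the same label. An object $I$ determines an equivalence relation $u$ with transversal $Z$, generated by the pairs $(i,\zeta(i))$. It also determines blocks $I_l:=\{i\mid l(i)=l\}$ and commuting idempotent maps $\tau_l\colon I\to I$, where $\tau_l$ acts as $\zeta$ on $I_l$ and fixes all other elements. The degree $u$ parts $E_u(I)$ and $F_{j,u}(I)$ are contravariant functors on $\mathcal D$, and
\[
\Theta:=(1-\tau_1^*)\cdots(1-\tau_D^*)
\]
is a natural endomorphism of each of them that commutes with $\partial$.

First, $\Theta$ vanishes on $E_u(I)$. Indeed, for $c\in B^I$ with $c^{-1}(v)=u$ we have
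\[
\Theta c=c|_Z\otimes\bigotimes_{l=1}^D\bigl(c|_{I_l}-(c\tau_l)|_{I_l}\bigr).
\]
Each of the $D$ differences telescopes into a sum of products that have a factor in $W_v$. Now apply (K3).

Second, each $F_{j,u}$ is a finitely generated projective functor on $\mathcal D$. To see this, fix a summand $P_B$ graded by $v$ and a map $\gamma\colon Z\to B$ whose values lie in distinct $v$-classes. The maps $c\colon I\to B$ of degree $u$ that extend $\gamma$ correspond naturally to the morphisms $I\to B_\gamma$. Here $B_\gamma$ is the object whose elements with label $(\zeta,l)$ form a copy of the $v$-class of $\gamma(\zeta)$. So $F_{j,u}$ is a finite direct sum of linearized representable functors.

Thus $\Theta$ is a chain map of a projective resolution and induces the zero map. It follows that $\Theta=\partial s+s\partial$ for natural maps $s\colon F_{j,u}\to F_{j+1,u}$ on $\mathcal D$. For each $j$ these maps are given by finite data, and only finitely many sizes of $Z$ occur.

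We now fix $j$ and define $h$ by recursion on $n$. For $n$ below a suitable constant, we choose any linear map that works. For larger $n$ we define $h$ on the degree $u$ part of $F_j([n])$. Let $Z$ consist of the least elements of the $u$-classes, and cut $[n]\setminus Z$ into $D$ consecutive blocks whose sizes differ by at most one. This makes $[n]$ an object of $\mathcal D$. For $\emptyset\ne T\subseteq[D]$, the map $\prod_{l\in T}\tau_l$ is a retraction $\pi_T$ onto a subset $J_T$ followed by the inclusion $\iota_T$. Since $n$ is large, $|J_T|\le(1-\frac1{2D})n$. We identify $J_T$ with $[|J_T|]$ and put
\[
h:=s-\sum_{\emptyset\ne T\subseteq[D]}(-1)^{|T|}\,\pi_T^*\,h\,\iota_T^*.
\]
If $z$ is a boundary of degree $u$, then each $\iota_T^*z$ is a boundary, and by induction $\partial hz=\Theta z-(\Theta-1)z=z$. Every boundary is a sum of homogeneous ones, so $h$ works. Finally, $\iota_T^*$ maps basis elements to basis elements. Hence evaluating $h$ on a basis element takes a recursion of depth $O(\log n)$ with fewer than $2^D$ branches at each node, and this runs in polynomial time.
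\qed

\medskip
The next two lemmas show that, up to modules of smaller rank, every finitely generated module is split.

\begin{lem}\label{lem:hull}
Let $N$ be a submodule of an $r$-split module, and let $\widehat N$ be the submodule generated by the homogeneous components of the elements of $N$. Then $\widehat N/N$ has rank $<r$.
\end{lem}
\emph{Proof:}
Let $\xi=\sum_u\xi_u\in N(I)$, and fix $u$ and $\rho\in I^r$. We must show that $\Delta_\rho^e\cdot\xi_u$ lies in $N$ for some $e$. If two entries of $\rho$ are $u$-equivalent, then a power of $\Delta_\rho$ kills $\xi_u$. Otherwise $\rho$ is a transversal of $u$, and we define $w\colon I\to[r]$ by $(i,\rho_{w(i)})\in u$.

Choose $D$ such that $(i-i')^D$ kills $\xi_{u'}$ for all $u'$ and all $(i,i')\in u'$. Write $\Delta_\rho^e=\sum_{w'}q_{w'}$ as in Lemma~\ref{lem:fractions}. If $w'(i)\ne w(i)$ for some $i$, then $q_{w'}$ kills $\xi_u$ because of its factors $i-\rho_{w(i)}$. If $q_w$ does not kill $\xi_{u'}$, then $(i,\rho_\nu)\notin u'$ whenever $\nu\ne w(i)$. In that case $\rho$ is a transversal of $u'$, and $u'=u$. Hence $\Delta_\rho^e\cdot\xi_u=q_w\cdot\xi_u=q_w\cdot\xi$, which lies in $N$.
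\qed

\begin{lem}\label{lem:subquotient}
Let $r\ge1$, and let $M$ be finitely generated of rank $<r+1$. Then $M$ has a submodule $M_0$ of rank $<r$ such that $M/M_0$ is a quotient of a submodule of an $r$-split module.
\end{lem}
\emph{Proof:}
Let $v$ be an equivalence relation on a set $B$ with at most $r$ classes. Let $Q(v,e)\subseteq P_B$ be spanned by the products with at least $e$ factors in $W_v$. This is a submodule, since $\sigma^*$ turns a factor $b-b'$ into $0$ or into $b\cdots b-b'\cdots b'$, and the latter telescopes. It is graded for the grading given by $v$, and $P_B/Q(v,e)$ is $r$-split. Let $Q(e)$ be the intersection of the $Q(v,e)$ over all such $v$. Then $P_B/Q(e)$ embeds into an $r$-split module.

Let $\xi\in M(B)$, and let $\varphi\colon P_B\to M$ be the corresponding morphism. It suffices to show that $\varphi(Q(e))$ has rank $<r$ for some $e$. We can then take for $M_0$ the sum of these submodules over a finite set of generators $\xi$.

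Choose $D$ such that $\Delta_\rho^D$ kills $\xi$ for all $\rho\in B^{r+1}$. Let $\rho\in B^r$, and let $q_w$ be as in Lemma~\ref{lem:fractions}. For $i\in B$, the tensor $\Delta_{(\rho,i)}$ agrees with $\Delta_\rho\prod_\nu(i-\rho_\nu)$ up to sign and the order of the factors. Hence $(i-\rho_{w(i)})^D$ kills $\Delta_\rho^Dq_w\cdot\xi$. The span of the $|B|$ vectors $i-\rho_{w(i)}$ contains $W_{\ker w}$. So by (K4) every element of $Q(|B|D)$ kills $\Delta_\rho^Dq_w\cdot\xi$. Summing over $w$ and using (K3), we obtain an exponent $e'$ with
\begin{equation}\label{eq:kill}
\varphi(t\Delta_\rho^{e'})=0\quad\text{for all $\rho\in B^r$ and all $t$ in $Q(|B|D)$.}
\end{equation}

Now let $e:=|B|D+r$, let $t\in Q(e)(I)$, and let $\rho'\in I^r$. Write $t=\sum_{\rho\in B^r}t_\rho$, where $t_\rho$ collects the basis elements $c$ with $c\circ\rho'=\rho$. Each $t_\rho$ arises from $t$ by applying linear maps in at most $r$ tensor positions, so it lies in $Q(|B|D)$. Since $\Delta_{\rho'}^{e'}\cdot t=\sum_\rho t_\rho\Delta_\rho^{e'}$, equation \eqref{eq:kill} shows that $\Delta_{\rho'}^{e'}$ kills $\varphi(t)$.
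\qed

\begin{thm}\label{thm:efficient}
Every finitely generated module is efficient.
\end{thm}
\emph{Proof:}
We use induction on the rank, starting with the zero module. Let $M$ have rank $<r+1$, and assume that the theorem holds for rank $<r$. By Lemmas~\ref{lem:subquotient} and~\ref{lem:exact} we may assume that $M=N_1/N_2$ for submodules $N_2\le N_1$ of an $r$-split module. Consider the natural morphism $M\to\widehat N_1/\widehat N_2$. Its target is $r$-split, and hence efficient by Lemma~\ref{lem:split}. Its kernel embeds into $\widehat N_2/N_2$, and its cokernel is a quotient of $\widehat N_1/N_1$. Both are efficient by Lemma~\ref{lem:hull} and the induction hypothesis. Lemma~\ref{lem:exact} now shows first that the image is efficient, and then that $M$ is.
\qed

\section{Algebras with edge term}\label{sec:edge}

We write $[x_i=y]$ for the indicator function of the condition $x_i=y$ on $A^n$. A function $A^n\to\F_p$ has \emph{degree at most $d$} if it is a linear combination of \emph{monomials} $[x_{i_1}=y_1]\cdots[x_{i_d}=y_d]$, where repetitions are allowed. Equivalently, it is a sum of functions that each depend on at most $d$ coordinates. It \emph{separates} $b$ from a set $S$ if it vanishes on $S$ but not at $b$. Put $\ell:=\lfloor\log_2a\rfloor$.

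\begin{lem}\label{lem:orbit}
Let $G\le\Sym(A)^n$ be a $p$-group, acting coordinatewise on $A^n$. Let $O$ be an orbit, and let $b\in A^n\setminus O$. Then some function $A^n\to\F_p$ of degree at most $a^\ell$ separates $b$ from $O$.
\end{lem}
\emph{Proof:}
Fix $o\in O$. For $i\in[n]$ choose subgroups $G=H_{i,0}\ge\dots\ge H_{i,\ell}$, each normal of index $1$ or $p$ in its predecessor, such that $H_{i,\ell}$ is the stabilizer of $o_i$ in the $i$-th coordinate. Put $X_j:=\prod_iH_{i,j}o_i$ and $G_j:=\bigcap_iH_{i,j}$. Then $O\subseteq X_0$, $X_\ell=\{o\}$, and $O\cap X_j=G_jo$.

Fix $j<\ell$, and regard $V:=\prod_iH_{i,j}/H_{i,j+1}$ as a vector space over $\F_p$. Define $\chi\colon A^n\to V$ as follows. Its $i$-th component at $x$ is $\gamma H_{i,j+1}$ if $x_i=\gamma o_i$ with $\gamma\in H_{i,j}$, and it is $0$ if there is no such $\gamma$. For $x\in X_j$ and $\gamma\in G_j$ we have $\chi(\gamma x)=\chi(\gamma o)+\chi(x)$, and $\chi(x)=0$ implies $x\in X_{j+1}$.

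Choose $\gamma_1,\dots,\gamma_s\in G_j$ such that the vectors $\chi(\gamma_\nu o)$ form a basis of the subspace $\chi(G_jo)$. Extend the dual basis to linear forms $\lambda_\nu$ on $V$. Let $c_\nu(x)\in\{0,\dots,p-1\}$ represent $-\lambda_\nu(\chi(x))$, and put
\[
\psi_j(x):=\gamma_1^{c_1(x)}\cdots\gamma_s^{c_s(x)}x.
\]
Then $\psi_j(x)\in Gx$ for all $x\in A^n$, and $\psi_j$ maps $O\cap X_j$ into $O\cap X_{j+1}$.

We claim that each function $[\psi_j(x)_i=y]$ has degree at most $a$. Through the $i$-th coordinate, the $p$-group $G$ acts on $\F_p^A$ by matrices that are unitriangular in a suitable basis. So every product of $a$ matrices of the form $\gamma-1$ is zero. For $0\le c<p$ we have $\gamma^c=\sum_{e<p}\binom ce(\gamma-1)^e$, and $\binom ce$ is a polynomial of degree $e$ in $c$ over $\F_p$. Hence the entries of the permutation matrix of $\gamma_1^{c_1}\cdots\gamma_s^{c_s}$ are polynomials of total degree at most $a-1$ in $c_1,\dots,c_s$. Each $c_\nu(x)$ has degree at most $1$. Multiplying the matrix by the vector $([x_i=y'])_{y'\in A}$ proves the claim.

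For $\psi:=\psi_{\ell-1}\circ\dots\circ\psi_0$, each function $[\psi(x)_i=y]$ therefore has degree at most $a^\ell$. Moreover $\psi(O)=\{o\}$, while $\psi(b)\in Gb$ differs from $o$ in some coordinate $i$. The function $1-[\psi(x)_i=o_i]$ is as required.
\qed

\begin{thm}\label{thm:equations}
Let $\ab{A}$ have a $k$-edge term, and let $d:=\max(k-1,a^\ell)$. Let $S$ be a subpower in $A^n$, and let $b\in A^n\setminus S$. Then there are a prime $p\le a$ and a function $A^n\to\F_p$ of degree at most $d$ that separates $b$ from $S$.
\end{thm}
\emph{Proof:}
Project onto a minimal set of coordinates on which $b$ is not matched by an element of $S$. We may thus assume that for each $i\in[n]$ some $u^{(i)}\in S$ agrees with $b$ outside the coordinate $i$. If $n<k$, the indicator function of $b$ will do. So let $n\ge k$. Enlarging $S$, we may assume that it is maximal among the subuniverses that omit $b$.

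Write tuples as pairs $(x,r)\in A\times A^{n-1}$, and consider the subuniverse
\[
S^+:=\{(x,r)\mid\exists y,r'\colon(x,r'),(y,r'),(y,r)\in S\}\supseteq S.
\]
If $b=(b_1,r)$ were in $S^+$ with witnesses $y,r'$, then \eqref{eq:par} would give
\[
b=t\bigl((y,r),(y,r'),(b_1,r'),u^{(1)},\dots,u^{(k)}\bigr)\in S.
\]
Hence $S^+=S$ by maximality. It follows that
\[
\theta:=\{((x,r),(x',r'))\in S^2\mid(x',r)\in S\}
\]
is a congruence of the algebra $\ab{S}$.

Put $u:=u^{(1)}$ and $v:=u^{(2)}$. The tuple $b$ consists of the first entry of $v$ and the remaining entries of $u$, so $(u,v)\notin\theta$. Let $\alpha\ge\theta$ be maximal among the congruences that omit $(u,v)$. Then $\alpha$ has a cover that contains $(u,v)$. Take $f$ and $U=f(S)$ from Lemma~\ref{lem:tct}. Being a polynomial of $\ab{S}$, the map $f$ extends to a map on $A^n$ that acts separately on each coordinate. So $f(b)$ consists of the first entry of $f(v)$ and the remaining entries of $f(u)$. Since $(f(u),f(v))\notin\theta$, we have $f(b)\notin S$, and in particular $f(b)\notin U$.

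Next we show that $U$ is an orbit of a $p$-subgroup of $\Sym(A)^n$ for some prime $p$. If $|U|=2$, we swap the two tuples in each coordinate. Otherwise consider the permutations $z\mapsto m(z,x,y)$ of $U$ for $x,y\in U$. They act coordinatewise, and their $i$-th components permute the $i$-th projection of $U$. Extend these components to $A$ by the identity. The resulting elements of $\Sym(A)^n$ generate a group that has $U$ as an orbit, because $m(x,x,y)=y$. As $|U|$ is a power of a prime $p$, a Sylow $p$-subgroup is still transitive on $U$. In both cases $p$ divides $a!$, so $p\le a$.

By Lemma~\ref{lem:orbit} some $g$ of degree at most $d$ separates $f(b)$ from $U$. Then $g\circ f$ has degree at most $d$ and separates $b$ from $S$.
\qed

\section{Encoding clones}\label{sec:encoding}

Let $\ab{A}$ have a $k$-edge term, let $d$ be as in Theorem~\ref{thm:equations}, and let $p\le a$ be a prime. We work with modules over $\F_p$. Put $B:=A^d$ and identify $B^I$ with $(A^I)^d$. Let $F$ be the free module in which $F(I)$ has basis $B^I\times B$ and $\sigma^*(c,y)=(c\circ\sigma,y)$. We evaluate elements of $F(I)$ at functions $f\colon A^I\to A$ by the linear extension of
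\[
(c,y)(f):=[f(c_1)=y_1]\cdots[f(c_d)=y_d].
\]
For $\sigma\colon J\to I$ and a function $f$ with variables indexed by $J$, define its \emph{minor} by $f^\sigma(x):=f(x\circ\sigma)$. Then
\begin{equation}\label{eq:minor}
(\sigma^*g)(f)=g(f^\sigma)\quad\text{for all }g\in F(I).
\end{equation}
Since $C$ is closed under minors, the spaces
\[
N_p(I):=\{g\in F(I)\mid g(f)=0\text{ for all term operations }f\colon A^I\to A\}
\]
form a submodule $N_p$ of $F$. By Lemma~\ref{lem:groebner} it is generated in arity $K$ for all large $K$. The purpose of this section is to recognize such a $K$.

Assume that $\ab{A}$ has finite type. Fix $K\ge|B|^2$, and let $N^K$ be the submodule generated by $N_p([K])$. Let $\Lambda$ be the vector space with basis $B$, equipped with the multilinear extensions of the basic operations of $\ab{A}^d$. Subalgebras of powers of $\Lambda$ are understood to be subspaces.

The space $\Lambda^{B^I}$ is dual to $F(I)$. Let $U(I)$ and $W(I)$ be the annihilators of $N_p(I)$ and $N^K(I)$ in this space. Then $U(I)$ is spanned by the term operations $B^I\to B$ of $\ab{A}^d$. So it is the subalgebra generated by the projections $x_i\colon c\mapsto c(i)$. Furthermore
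\[
W(I)=\{g\mid g^\sigma\in U([K])\text{ for all }\sigma\colon I\to[K]\}
\]
is a subalgebra that contains $U(I)$.

The algebras $U(I)$ and $W(I)$ have the same restrictions to any two points $c,c'\in B^I$. Indeed, there is $\varepsilon\colon I\to I$ with at most $|B|^2$ values such that $c\varepsilon=c$ and $c'\varepsilon=c'$. This map factors through $[K]$. So for $g\in W(I)$ the function $g^\varepsilon$ lies in $U(I)$, and it agrees with $g$ at $c$ and $c'$.

An \emph{action} consists of a space $V=\F_p^v$ with $v\le|B|$, together with a multilinear map $f_i\colon\Lambda^{i-1}\times V\times\Lambda^{r-i}\to V$ for each basic operation $f$, say of arity $r$, and each $i\in[r]$. There are only finitely many actions. A \emph{derivation at $c\in B^I$} is a linear map $\delta\colon W(I)\to V$ such that
\begin{equation}\label{eq:der}
\delta(f(g_1,\dots,g_r))=\sum_{i=1}^rf_i\bigl(g_1(c),\dots,\delta(g_i),\dots,g_r(c)\bigr)
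\end{equation}
for all basic operations $f$ and all $g_1,\dots,g_r\in W(I)$. The next lemma is a Frattini-type criterion for generation.

\begin{lem}\label{lem:derivation}
We have $U(I)\ne W(I)$ if and only if, for some action and some $c\in B^I$, there is a nonzero derivation at $c$ that vanishes on all projections $x_i$.
\end{lem}
\emph{Proof:}
The kernel of a derivation is a subalgebra, which gives one direction. For the other, let $Y\subseteq B^I$ be minimal such that the restrictions $U$ and $W$ of $U(I)$ and $W(I)$ to $Y$ are different. Then $|Y|\ge3$. For $c\in Y$ let $W_c$ be the set of elements of $W$ that vanish outside $c$. By minimality, $W=U+W_c$. Fix distinct $c,c',c''\in Y$. The space $V:=W/U\cong W_c/(U\cap W_c)$ is nonzero and has dimension at most $|B|$.

If two of $g_1,\dots,g_r\in W$ lie in $W_c$, then $f(g_1,\dots,g_r)\in U$. To see this, replace one of the two by an element of $U$ that agrees with it outside $c'$, and the other by an element of $U$ that agrees with it outside $c''$. Replace each remaining argument by an element of $U$ that agrees with it at $c$. The new value of $f$ lies in $U$. Like the old one it vanishes outside $c$, and the two agree at $c$.

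For $w\in W_c$ and $g_j\in W$, the element $f(g_1,\dots,w,\dots,g_r)$, with $w$ in position $i$, depends only on $w$ and the values $g_j(c)$. We may therefore take the $g_j$ in $U$, and so this element lies in $U$ if $w$ does. Hence
\[
f_i\bigl(g_1(c),\dots,w+U,\dots,g_r(c)\bigr):=f(g_1,\dots,w,\dots,g_r)+U
\]
is well defined. Extending these maps multilinearly to all of $\Lambda$ gives an action. Let $\delta\colon W(I)\to W\to V$ be the natural map. Write each restricted argument $g_j$ as $u_j+w_j$ with $u_j\in U$ and $w_j\in W_c$, and expand $f(g_1,\dots,g_r)$. Modulo $U$ only the terms with exactly one $w_j$ remain, and this yields \eqref{eq:der}.
\qed

\begin{lem}\label{lem:decide}
Given the operation tables of $\ab{A}$ and the numbers $k$, $p$, and $K\ge|B|^2$, one can decide whether $N_p$ is generated in arity $K$.
\end{lem}
\emph{Proof:}
We can compute $C^{[K]}$, hence $N_p([K])$, and hence a finite presentation of $M:=F/N^K$. Since $M(I)$ is dual to $W(I)$, the $r$-linear maps $W(I)^r\to V$ are the elements of $M(I)^{\otimes r}\otimes V$. Let $L$ be the module with $L(I)=\F_p^I$ and $\sigma^*\lambda=\lambda\circ\sigma$. For each action define
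\[
\Psi\colon P_B\otimes M\otimes V\to P_B\otimes\Bigl(L\oplus\bigoplus_fM^{\otimes r_f}\Bigr)\otimes V,
\]
where $f$ runs over the basic operations and $r_f$ is the arity of $f$, by
\[
\Psi(c\otimes\delta):=c\otimes\bigl((\delta(x_i))_{i\in I},\,(\Phi_f)_f\bigr).
\]
Here $\Phi_f$ is the multilinear map given by the difference of the two sides of \eqref{eq:der}. For $\sigma\colon J\to I$, the map $g\mapsto g^\sigma$ is an algebra homomorphism $W(J)\to W(I)$ with $g^\sigma(c)=g(c\circ\sigma)$ and $x_j^\sigma=x_{\sigma(j)}$. Hence $\Psi$ is a morphism of modules. On each $I$ it is a direct sum of linear maps indexed by $c\in B^I$. So Lemma~\ref{lem:derivation} shows that $N^K=N_p$ if and only if $\Psi$ is injective for every action.

The module $L$ is the quotient of $P_{\{0,1\}}$ by the relations $1_{X\cup Y}=1_X+1_Y$ for disjoint sets $X,Y$, and these are generated by one relation in arity~$3$. Since $P_{B_1}\otimes P_{B_2}=P_{B_1\times B_2}$, presentations of tensor products can be computed from presentations of the factors. So we have finite presentations of the source and the target of $\Psi$, and we can evaluate $\Psi$ on the generators. Now Lemma~\ref{lem:groebner}\,(2) applies.
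\qed

\section{Relations}\label{sec:rels}

We can now prove the main result. In statements about running times, the algebra $\ab{A}$ is fixed.

\begin{thm}\label{thm:main}
Let $\ab{A}$ be a finite algebra with few subpowers, and let $C$ be its clone of term operations. Then there is $K\in\N$ such that the relation $R:=C^{[K]}$ has the following properties.
\begin{enumerate}
\item There is a polynomial-time algorithm that, given $s_1,\dots,s_m\in A^n$, returns a primitive-positive formula over $R$ that defines the subuniverse of $\ab{A}^n$ generated by $s_1,\dots,s_m$.
\item There is a polynomial $q$ such that for all $n$, every subalgebra of $\ab{A}^n$ has a primitive-positive definition over $R$ of length at most $q(n)$. In particular $C=\Pol(A,\{R\})$.
\end{enumerate}
Moreover, there is an algorithm that computes such $K$ and $R$ from the operation tables of any finite algebra of finite type with few subpowers.
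\end{thm}
\emph{Proof:}
Let $K$ be any number such that $N_p$ is generated in arity $K$ for every prime $p\le a$. For each $p$, take a free resolution of $F/N_p$ in which $F_0=F$ and $F_1$ is a sum of copies of $P_{[K]}$. A basis element of $F_1([m])$ then consists of a summand and a map $\sigma\colon[m]\to[K]$, and $\partial$ sends it to $\sigma^*g$ for some $g\in N_p([K])$. By Theorem~\ref{thm:efficient} and Lemma~\ref{lem:exact} there are linear maps $h\colon F([m])\to F_1([m])$, computable in polynomial time, with $\partial hg=g$ for all $g\in N_p([m])$.

(1) For $i\in[n]$ let $c_i\in A^m$ be the tuple of $i$-th entries of $s_1,\dots,s_m$. The subuniverse in question is
\[
S=\{(f(c_1),\dots,f(c_n))\mid f\in C^{[m]}\}.
\]
To each of the $(an)^d$ formal monomials $\gamma=[x_{i_1}=y_1]\cdots[x_{i_d}=y_d]$ we assign the basis element $\tilde\gamma:=((c_{i_1},\dots,c_{i_d}),(y_1,\dots,y_d))$ of $F([m])$. We extend this assignment linearly. Then $\tilde\gamma(f)=\gamma(f(c_1),\dots,f(c_n))$ for every function $f\colon A^m\to A$. Hence
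\begin{equation}\label{eq:valid}
\gamma\text{ vanishes on }S\iff\tilde\gamma\in N_p([m])\iff\partial h\tilde\gamma=\tilde\gamma.
\end{equation}
Let $\Sigma$ be the set of all maps $\sigma\colon[m]\to[K]$ that occur in $h\tilde\gamma$ for some monomial $\gamma$ and some prime $p\le a$. It can be computed in polynomial time, and so can the formula
\[
\varphi(x_1,\dots,x_n):=\exists(z_c)\colon\bigwedge_{\sigma\in\Sigma}R\bigl((z_{w\circ\sigma})_{w\in A^K}\bigr)\wedge\bigwedge_{i\in[n]}x_i=z_{c_i}.
\]
Here we quantify only over those variables $z_c$, $c\in A^m$, that actually occur.

If $b=(f(c_1),\dots,f(c_n))$ with $f\in C^{[m]}$, then the values $z_c:=f(c)$ witness $\varphi(b)$. Conversely, assume $\varphi(b)$, and extend the witnesses arbitrarily to a function $f\colon A^m\to A$. Then $b_i=f(c_i)$ for all $i$, and $f^\sigma\in C^{[K]}$ for all $\sigma\in\Sigma$. Let $\gamma\colon A^n\to\F_p$, with $p\le a$, have degree at most $d$ and vanish on $S$. By \eqref{eq:valid}, $\tilde\gamma$ is a linear combination of elements $\sigma^*g$ with $\sigma\in\Sigma$ and $g\in N_p([K])$. By \eqref{eq:minor} each of these vanishes at $f$. So $\gamma(b)=0$, and Theorem~\ref{thm:equations} yields $b\in S$.

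(2) The subsets of an irredundant generating set of size $m$ generate $2^m$ different subuniverses. Since $\ab{A}$ has few subpowers, every subalgebra of $\ab{A}^n$ therefore has a generating set of size polynomial in $n$, and (1) applies. Consequently a function that preserves $R$ preserves all subpowers, and so it lies in $C$. Conversely, every member of $C$ preserves $R$.

For the last statement, search through the term operations until a $k$-edge operation is found for some $k$. Then test $K=|B|^2,|B|^2+1,\dots$ for all primes $p\le a$ by Lemma~\ref{lem:decide}. This process stops by Lemma~\ref{lem:groebner}\,(1).
\qed

\begin{cor}\label{cor:smp}
If a finite algebra $\ab{A}$ has few subpowers, then $\mathrm{SMP}(\ab{A})$ is solvable in polynomial time.
\end{cor}
\emph{Proof:}
For each prime $p\le a$, the functions of degree at most $d$ that vanish on $S$ are given by the linear condition \eqref{eq:valid}. Compute a basis for them by Gaussian elimination. By Theorem~\ref{thm:equations}, $b\in S$ if and only if all these basis functions vanish at $b$.
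\qed

\begin{cor}\label{cor:equiv}
For a finite algebra $\ab{A}$ the following are equivalent.
\begin{enumerate}
\item $\ab{A}$ has few subpowers.
\item The subpowers of $\ab{A}$ have primitive-positive definitions of polynomial length over some finite set of subpowers.
\item There is $d$ such that every subpower of $\ab{A}$ is the common zero set of functions of degree at most $d$ with values in the fields $\F_p$, $p\le|A|$.
\end{enumerate}
\end{cor}
\emph{Proof:}
Theorems~\ref{thm:main} and~\ref{thm:equations} show that (1) implies (2) and (3). Under (2) a subalgebra of $\ab{A}^n$ is determined by a formula of polynomial length. Under (3) it is determined by one subspace, for each $p\le a$, of a space of dimension at most $(an)^d$. Either way it has a description with polynomially many bits, which gives (1).
\qed

\medskip
Statement (2) does not depend on the choice of a finite set of relations that determines $C$, since two such sets define each other. So Corollary~\ref{cor:equiv} proves \cite[Conjecture~1.1]{BK}. For a finite group it replaces the exponential bounds in \cite[Corollary~6.5]{AMM} by polynomial ones.

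\begin{cor}
Given finitely many operations on a finite set $A$ that generate a clone $C$ with an edge operation, and given a finite set $\Gamma$ of relations on $A$, one can decide whether $C=\Pol(A,\Gamma)$.
\end{cor}
\emph{Proof:}
Compute $R$ by Theorem~\ref{thm:main}. Then check that the given operations preserve $\Gamma$ and that all $|R|$-ary members of $\Pol(A,\Gamma)$ preserve $R$.
\qed

\section{Concluding remarks}

For algebras of finite type, Corollary~\ref{cor:smp} also follows from Theorem~\ref{thm:equations} alone, by an explicit algorithm. For a prime $p\le a$, let $\phi(x)\in\F_p^{(an)^d}$ be the list of the values of all monomials at $x\in A^n$. Start with $X:=\{s_1,\dots,s_m\}$. As long as some basic operation, applied to members of $X$, produces a tuple $x$ with $\phi(x)$ outside the span of $\phi(X)$, add $x$ to $X$. This happens at most $(an)^d$ times. Since $\phi(f(x_1,\dots,x_r))$ is a multilinear function of $\phi(x_1),\dots,\phi(x_r)$, the final span contains $\phi(S)$. Hence $b\in S$ if and only if $\phi(b)$ lies in this span for every $p\le a$.

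Two quantitative questions remain open. The degree of the polynomial $q$ in Theorem~\ref{thm:main} depends on $\ab{A}$. For algebras with a $k$-edge term in a residually finite variety, definitions of length $O(n^k)$ exist \cite{BK}, and we do not know whether this bound holds in general. Also, our algorithm for $K$ relies on a well partial order for its termination, and we have no explicit bound on $K$ in terms of $|A|$ and the arities of the basic operations.

\end{document}
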